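\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\DeclareMathOperator{\dv}{div}

\title{Stability of the Calder\'on problem for half-H\"older conductivities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove uniqueness and logarithmic stability for the Calder\'on problem in dimension $n\ge3$ for conductivities $\gamma\in C^{0,1/2}(\overline\Omega)$ of arbitrary norm. The result also holds for conductivities $\gamma A$, where $A$ is any known smooth anisotropic matrix. The main tool is a Carleman estimate for functions of two points, whose weight is the squared distance of a negatively curved conformal metric.
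\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a bounded open set $\Omega\subset\R^n$ with Lipschitz boundary, and a smooth map $A$ from $\R^n$ to the real symmetric positive definite matrices. To a scalar function $\gamma$, bounded above and below by positive constants, we associate the Dirichlet-to-Neumann map
\[
\langle\Lambda_\gamma f,v|_{\partial\Omega}\rangle=\int_\Omega\gamma A\nabla u\cdot\nabla v\,dx,\qquad v\in H^1(\Omega),
\]
where $\nabla\cdot(\gamma A\nabla u)=0$ in $\Omega$ and $u|_{\partial\Omega}=f$. We measure these maps in the norm of operators from $H^{1/2}$ to $H^{-1/2}$. The problem is to determine $\gamma$ from $\Lambda_\gamma$. For $A=I$ this is Calder\'on's problem \cite{C}, and for general $A$ it is the anisotropic problem in a fixed conformal class.

\begin{theorem}\label{th:main}
Let $n\ge3$, $M>1$ and $0\le\delta<1/2$. There is $C=C(n,\Omega,A,M,\delta)$ with the following property. If $\gamma_j\ge1/M$, $\|\gamma_j\|_{C^{0,1/2}(\overline\Omega)}\le M$ and $\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|\le\varepsilon$ with $0<\varepsilon<1/2$, then
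\[
\|\gamma_1-\gamma_2\|_{C^{0,\delta}(\overline\Omega)}\le C\,|\log\varepsilon|^{-\frac{1-2\delta}{36(n+1)}}.
\]
In particular, $\Lambda_\gamma$ determines $\gamma$ among positive functions in $C^{0,1/2}(\overline\Omega)$.
\end{theorem}

The H\"older quotient is not required to be small, either globally or at small scales. No geometric condition is imposed on $A$.

In the plane, uniqueness holds for bounded conductivities \cite{AP}. For $n\ge3$ and $A=I$, Sylvester and Uhlmann \cite{SU} proved it for smooth conductivities. The regularity was lowered in \cite{B,PPU}, then to $C^1$ by Haberman and Tataru \cite{HT}, to Lipschitz by Caro and Rogers \cite{CR}, and to $W^{1,n}$ in \cite{H,CJLT}. The closest result we know is Liu's \cite{L}, which gives uniqueness in $C^{0,\alpha}$ for $n=3$ and $\alpha>0.8146\ldots$. The same paper proves unique continuation for $C^{0,1/2}$ conductivities. For merely bounded conductivities, a counterexample to uniqueness is given in \cite{O1}.

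Logarithmic stability goes back to Alessandrini \cite{A88}, and it cannot be improved to H\"older stability \cite{M}. Our starting point is the theorem of Caro, Garc\'ia and Reyes \cite{CGR}, who proved it in $C^{1,\epsilon}$; see also \cite{T}. In a fixed conformal class, uniqueness for smooth coefficients was proved for admissible geometries in \cite{DKSU}, and stability with an iterated logarithm in \cite{CS}. Uniqueness for arbitrary smooth metrics is the subject of the preprint \cite{O2}.

The exponent $1/2$ is critical for Carleman estimates. If the Liouville transform is applied to the frequencies of $\gamma$ below $\tau$, the resulting potential has size $\tau^{3/2}$. This is exactly what a strictly convex Carleman weight can absorb, provided its convexity is large compared with the H\"older norm. Two such weights do not cancel in a product of solutions, so the usual complex geometrical optics argument breaks down.

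We work instead with the kernel of the map that sends a solution for $\gamma_2$ to the solution for $\gamma_1$ with the same boundary values. We estimate this kernel with the weight $\exp(Td(x,y)^2/2)$, which equals one on the diagonal. Here $d$ is the distance of a conformal metric whose curvature is negative enough to dominate the H\"older norm. The convexity of $d^2$ degenerates at the diagonal. We compensate by using ellipticity along the diagonal and the oscillation of the rough coefficients.

Matching solutions through their boundary values is a familiar idea in the anisotropic problem; see for instance \cite{LLS}. Our integration by parts is modelled on H\"ormander's $L^2$ estimates for $\bar\partial$ \cite{Ho}, and the use of a Bergman projection in one group of variables on Berndtsson's work \cite{Be}. Smoothing the conductivity at a scale tied to the Carleman parameter appears in \cite{PPU,L}. Convexity was used to remove a smallness assumption in \cite{CR}.

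Section \ref{sec:bi} extends the conductivities and introduces the metric and the kernel. Section \ref{sec:car} contains the weighted estimates, which involve only the smooth metric. Theorem \ref{th:main} is proved in Section \ref{sec:st}, and Section \ref{sec:fin} lists some open questions.

The proof uses three large parameters. We choose $\lambda$ first, then $K$ depending on $\lambda$, and then $T$ depending on both. The symbols $\lesssim$ and $\approx$ hide constants that depend only on $n,\Omega,A,M$, and \emph{not on $\lambda,K,T$}. The constants in $C_\lambda$, $c_\lambda$ and $O_\lambda$ may also depend on $\lambda$. We write $o(1)$ for a quantity which, for fixed $\lambda$, is as small as we please once $K$ and then $T$ are large. A plain $C$ may depend on $\lambda$ and $K$, but not on $T$. Functions are real-valued, except when we take a Fourier transform.

\section{From the boundary to the interior}\label{sec:bi}

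Choose concentric Euclidean balls with $\Omega\Subset B_0\Subset B_1\Subset B_2\Subset B_3$. After modifying $A$ away from $\overline\Omega$ and translating, we may assume that $A=I$ outside $B_0$ and that $B_3\subset\{x^n>0\}$. The following reduction is standard; compare \cite{A90,CGR,L}.

\begin{lemma}\label{lem:ext}
The functions $\gamma_j$ have extensions to $\R^n$ such that $\log\gamma_j$ is compactly supported in $B_0$ and $\|\log\gamma_j\|_{C^{0,1/2}}\lesssim1$. The Dirichlet-to-Neumann maps $\Lambda_j$ of $\gamma_jA$ on $B_1$ satisfy $\|\Lambda_1-\Lambda_2\|\lesssim\varepsilon$.
\end{lemma}

\begin{proof}
Let $x_0\in\partial\Omega$. Take $f_l$ of norm one in $H^{1/2}(\partial\Omega)$, with supports shrinking to $x_0$, and let $u_l$ solve $\nabla\cdot(A\nabla u_l)=0$ with trace $f_l$. Then $u_l\to0$ weakly in $H^1$ and strongly in $L^2$. By Caccioppoli's inequality, $\nabla u_l\to0$ in $L^2$ outside any neighbourhood of $x_0$. Thus $(\gamma_j-\gamma_j(x_0))\nabla u_l\to0$ in $L^2(\Omega)$, and
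\[
\langle\Lambda_{\gamma_j}f_l,f_l\rangle-\gamma_j(x_0)\int_\Omega A\nabla u_l\cdot\nabla u_l\longrightarrow0 .
\]
The integrals are $\gtrsim1$ for large $l$. Hence $|\gamma_1-\gamma_2|\lesssim\varepsilon$ on $\partial\Omega$.

Outside $\Omega$ put $\gamma_j(x)=\min\{M,\inf_{z\in\partial\Omega}(\gamma_j(z)+M|x-z|^{1/2})\}$, and multiply $\log\gamma_j$ by a fixed cutoff. Then $|\gamma_1-\gamma_2|\lesssim\varepsilon$ outside $\Omega$. Moreover,
\[
\langle\Lambda_jf,f\rangle=\min_{u|_{\partial B_1}=f}\Big(\int_{B_1\setminus\Omega}\gamma_jA\nabla u\cdot\nabla u+\langle\Lambda_{\gamma_j}u|_{\partial\Omega},u|_{\partial\Omega}\rangle\Big).
\]
Using each minimizer as a competitor in the other problem finishes the proof.
\end{proof}

Mollifying $\log\gamma_j$ at an arbitrarily small scale preserves these bounds. We therefore assume that $\gamma_j$ is smooth. Smoothness will only be used qualitatively.

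Define
\[
g_0=(\det A)^{1/(n-2)}A^{-1},\qquad t=e^{\lambda x^n},\qquad g=e^{2t}g_0,\qquad k=\lambda e^{-t}\frac{t^2}{(1+t)^2}.
\]
Let $d=d(x,y)$ be the distance of $g$. The indices $1$ and $2$ will refer to the variables $x$ and $y$. Thus $k_1=k(x)$ and $k_2=k(y)$. We set
\[
s=(k_1+k_2)d,\qquad h_j=\min(s,1)^2(1+k_jd).
\]

\begin{lemma}\label{lem:geo}
For large $\lambda$, the metric $g$ is complete and negatively curved, so $d^2$ is smooth. Let $\Gamma$ be parallel transport from $y$ to $x$ along the geodesic, and let $\perp$ denote the component normal to that geodesic. For a tangent vector $\xi=(\xi_1,\xi_2)$ at $(x,y)$,
\begin{equation}\label{eq:hess}
\nabla^2(d^2/2)(\xi,\xi)\ge\tfrac9{10}|\xi_1-\Gamma\xi_2|^2+c\sum_jh_j|\xi_j^\perp|^2,
\end{equation}
where $c>0$ is independent of $\lambda$.
\end{lemma}

\begin{proof}
Completeness follows from $g\ge g_0$. Given a tangent plane, split the $g_0$-gradient of $x^n$ into its tangential and normal parts $e'$ and $e''$. The formula for a conformal change gives
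\[
e^{2t}\sec_g=-\lambda^2t|e'|_{g_0}^2-\lambda^2t^2|e''|_{g_0}^2+O(1+\lambda t)\mathbf 1_{B_0}.
\]
Since $t\ge1$ on $B_0$, for large $\lambda$ we have $-\sec_g\gtrsim S:=\lambda^2e^{-2t}t^2/(1+t)$.

Let $J$ be the Jacobi field with end values $\xi_1,\xi_2$. The left side of \eqref{eq:hess} equals
\[
I=d\int_0^d\big(|J'|^2-\sec_g|J^\perp|^2\big)\ge|\xi_1-\Gamma\xi_2|^2.
\]
Along a unit speed geodesic, $|t'|\lesssim\lambda te^{-t}$. So $S$ changes by a bounded factor over a length $\ell\approx e^t/(\lambda(1+t))$. Note that $S\ell^2\lesssim1$, $S\ell\approx k$ and $S\ge k^2$. The trace inequality on an interval of length $\min(d,\ell)$ at each endpoint gives
\[
I\gtrsim\min(k_j^2d^2,k_jd)\,|\xi_j^\perp|^2 .
\]
Since $I$ also controls $|\xi_1^\perp-\Gamma\xi_2^\perp|^2$, we get $I\gtrsim h_j|\xi_j^\perp|^2$ for both $j$. A convex combination of the two lower bounds proves \eqref{eq:hess}.
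\end{proof}

From now on gradients, divergences and volumes refer to $g$. Convolutions remain Euclidean. We fix a smooth radial mollifier $\varphi\ge0$ supported in the unit ball, and write $v^r=v*\varphi_r$.

Take $\chi_0\in C_c^\infty(B_2)$ equal to one near $\overline{B_1}$, and put
\[
a_j=\tfrac12\log\gamma_j-\tfrac{n-2}2\chi_0t,\qquad L_j=\dv(e^{2a_j}\nabla\,\cdot\,).
\]
On $B_1$ the energy form of $L_j$ is that of $\gamma_jA$. Define
\[
p=a_2-a_1,\qquad q=e^{-p}-1=(\gamma_1/\gamma_2)^{1/2}-1,\qquad\omega(r)=\sup_{|z|\le r}\|q-q(\cdot-z)\|_{L^2}.
\]
The functions $p$ and $q$ are supported in $B_0$ and have comparable increments. By Plancherel's theorem, for small $r$,
\begin{equation}\label{eq:mod}
\|p-p^r\|_{L^2}+r\|\nabla p^r\|_{L^2}+r^{-1}\|p-p^r\|_{H^{-1}}\le C\omega(r)\le Cr^{1/2}.
\end{equation}

Let $Y$ be a geodesic ball centred in $B_0$, and let $\vartheta Y$ be the concentric ball with radius multiplied by $\vartheta$. We take $Y$ so large that $y\in\frac14Y$ whenever $x\in\overline{B_3}$ and $s(x,y)\le3$.

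Let $\mathcal S=\{v\in L^2(Y):L_2v=0\}$. Given $v\in\mathcal S$, solve $L_1\tilde v=0$ in $B_1$ with $\tilde v=v$ on $\partial B_1$. Define
\[
Wv=\tilde v-e^{p^r}v\quad\text{in }B_1,\qquad Wv=0\quad\text{outside }B_1.
\]

\begin{proposition}\label{pr:kernel}
For small $r$, the operator $W$ has a kernel in $H_0^1(B_1;L^2(Y))$, and $W1=1-e^{p^r}$. For every test function $z$,
\begin{multline}\label{eq:W}
\langle L_1Wv,z\rangle=\int e^{a_1+a_2}\Big(2\sinh(p^r-p)\nabla z\cdot\nabla v\\
+\nabla p^r\cdot\big(e^{p^r-p}v\nabla z+e^{p-p^r}z\nabla v\big)\Big)-\langle(\Lambda_1-\Lambda_2)v,z\rangle .
\end{multline}
The last term has a kernel of norm at most $C\varepsilon$ in $H^{-1}(B_3;L^2(Y))$.
\end{proposition}

\begin{proof}
Schauder estimates give $|v|+|\nabla v|\le C\|v\|_{L^2(Y)}$ on $B_1$. So the restriction $\mathcal S\to H^1(B_1)$ has Hilbert--Schmidt norm at most $C$, which gives both assertions about kernels. Identity \eqref{eq:W} follows from
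\[
\langle\Lambda_1v,z\rangle=\int_{B_1}e^{2a_1}\nabla\tilde v\cdot\nabla z,\qquad
\langle\Lambda_2v,z\rangle=\int_{B_1}e^{2a_2}\nabla v\cdot\nabla(e^{-p^r}z).\qedhere
\]
\end{proof}

\section{Carleman estimates in two variables}\label{sec:car}

We work on $B_3\times Y$. Let $\psi=d(\cdot,o)^2/2$, where $o$ is a point at distance at least one from $B_3$. Then $\nabla^2\psi\ge g$, and $|\nabla\psi|\ge1$ on $B_3$. Put
\[
\phi=\tfrac T2d^2+K(\psi(x)+\psi(y)),\qquad P_j=e^\phi\Delta_je^{-\phi},\qquad D_j=\nabla_j-\nabla_j\phi .
\]
The operators $P_1$ and $P_2$ commute. Differentiation along the diagonal is given by
\[
Z=\nabla_1+\Gamma\nabla_2,
\]
with components $Z_i$ in a fixed orthonormal frame at $x$. We have $Zd^2=0$. Hence $Z\phi=KE$, where $E=\nabla\psi(x)+\Gamma\nabla\psi(y)$.

Fix a smooth nondecreasing function $\theta$, equal to the identity on $[0,1/2]$ and to one on $[1,\infty)$. Define
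\begin{gather*}
\tau=(T^2d^2+T)^{1/2},\qquad\tau_*=(T^2d^2+K^{3/5}T)^{1/2},\qquad\varpi^2=\theta\big((k_1+k_2)\tau_*/T\big),\\
\kappa_j=T\varpi^4(1+k_j\tau_*/T)+K,\qquad w=(T\varpi^4+K)^{1/2}\tau,\qquad N=\varpi\tau_* .
\end{gather*}
Here $\tau$ is the local frequency, $\kappa_j$ is the available convexity, and $N$ will be the frequency along the diagonal. Note that $\varpi=1$ where $s\ge1$. Considering separately the cases $Td^2\le K^{3/5}$ and $Td^2>K^{3/5}$, one checks that
\begin{equation}\label{eq:sizes}
\begin{gathered}
c_\lambda\tau_*\le T\varpi^2\le C_\lambda\tau_*,\qquad c_\lambda\tau_*^2/T\le\kappa_j\lesssim Th_j+K,\qquad T+\kappa_j\lesssim\tau^2,\\
k_j\tau_*\lesssim\varpi^2(T+\kappa_j),\qquad T^{1/2}\varpi^2(\tau\tau_*)^{1/2}\lesssim w\lesssim T^{1/2}\varpi\tau .
\end{gathered}
\end{equation}

By a \emph{weight} we mean a product of fixed powers of $T$, $T+\kappa_j$ and the functions just defined. Weights satisfy $|\nabla^ib|\lesssim T^{i/2}b$ and $|Zb|\le C_\lambda b$. Given $\eta>0$, every weight is comparable to a function with
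\begin{equation}\label{eq:slow}
|\nabla^ib|\le\eta T^{i/2}b,\qquad i=1,2,
\end{equation}
with constants depending only on $\eta$ and the powers. Indeed, it suffices to replace each factor $\tau$ by $(T^2d^2+C_\eta T)^{1/2}$. The function $\varpi$ itself satisfies \eqref{eq:slow} with $\eta=o(1)$.

The third covariant derivatives of $d^2$ vanish on the diagonal. Therefore
\begin{equation}\label{eq:phi}
\begin{gathered}
|\nabla\phi|\lesssim\tau,\qquad|\nabla^2\phi|\lesssim T^{1/2}\tau,\qquad|\nabla^3\phi|\le C_\lambda\tau,\qquad|\nabla^2\phi|+|\nabla^4\phi|\le C_\lambda T,\\
nT\le\Delta_j\phi\le nT+C_\lambda\tau,\qquad|\nabla_j\nabla_l\phi|^2=nT^2+O_\lambda(\tau^2+KT).
\end{gathered}
\end{equation}

Write $\D_jv=(v,\tau^{-1}\nabla_jv)$ and $\D v=(v,\tau^{-1}\nabla v)$. Let $\|\cdot\|$ be the norm of $L^2(B_3\times Y)$. Set $\|v\|_+=\|\D_1v\|$, and let $\|\cdot\|_-$ be the dual norm on $H^{-1}(B_3;L^2(Y))$. A prime on a norm means that $y$ is restricted to $\frac9{10}Y$. Multiplication by a function $c$ with $|\D_1c|\lesssim1$ is bounded in all these norms.

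Fix cutoffs $\chi_1\in C_c^\infty(B_3)$ and $\chi_2\in C_c^\infty(\frac9{10}Y)$ with values in $[0,1]$. We take $\chi_1=1$ near $\overline{B_2}$ and $\chi_2=1$ near $\frac45\overline Y$.

We will often use the \emph{interior estimate}
\[
\|b\D_j^2v\|_{\rm loc}\lesssim\|bv\|+\|b\tau^{-2}P_j^*v\|,
\]
where $b$ is a weight and the $j$th variable is restricted to a fixed compact set. It follows from \eqref{eq:phi} by integration by parts. Derivatives of cutoffs and curvature terms are absorbed because $\tau\ge T^{1/2}$. For $\D_jv$ no restriction is needed if $v$ vanishes at the boundary in that variable. The analogous estimates hold for $P_1^*+P_2^*$, and for higher derivatives.

For a pair $\bmu=(\mu_1,\mu_2)$ we write
\[
\PP\bmu=P_1\mu_1+P_2\mu_2,\qquad u=\mu_1+\mu_2 .
\]
We call $\bmu$ \emph{regular} if $\mu_1\in H^2(B_3;L^2(Y))$, $\mu_2\in L^2(B_3;H_0^2(Y))$, both are compactly supported in $x$, and $P_2^*\mu_1=0$.

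\begin{proposition}\label{pr:basic}
If $\bmu$ is regular and $F=\PP\bmu$, then
\begin{gather}
\sum_j\|\kappa_j^{1/2}\tau\D_j\mu_j\|+T^{1/2}\|\varpi^{1/2}Z\mu_1\|'\lesssim\|F\|,\label{eq:b1}\\
T^{1/2}\big(\|Z\mu_1\|'+\|\tau\D_2u\|'\big)\lesssim\|F\|+C_\lambda KT^{1/2}\|\mu_1\|,\label{eq:b2}\\
KT^{1/2}\|\mu_1\|\le C_\lambda K^{1/4}\|F\|.\label{eq:b3}
\end{gather}
\end{proposition}

\begin{proof}
Write $\D\bmu=(\D_1\mu_1,\D_2\mu_2)$ and
\begin{equation}\label{eq:G}
G=D_1\mu_1-\Gamma D_2\mu_2=Z\mu_1-KE\mu_1-\Gamma D_2u .
\end{equation}
Set
\begin{align*}
\Q_0&=\sum_j\|P_j^*\mu_j\|^2+T\sum_j\|h_j^{1/2}(D_j\mu_j)^\perp\|^2+K\|\tau\D\bmu\|^2,\\
\Q&=\Q_0+T\|G\|^2+T^2\|u\|^2+\|F\|^2 .
\end{align*}
We will prove the three estimates with $\Q^{1/2}$ in place of $\|F\|$, and then show that $\Q\lesssim\|F\|^2$.

\emph{Step 1: the commutator identity.} We have
\begin{equation}\label{eq:diff}
P_l^*-P_l=4\nabla_l\phi\cdot\nabla_l+2\Delta_l\phi .
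\end{equation}
Commuting this with $P_j$ and integrating by parts in the $l$th variable gives
\begin{multline}\label{eq:comm}
\langle[P_l^*,P_j]\mu_j,\mu_l\rangle=8\int\nabla^2\phi(D_j\mu_j,D_l\mu_l)\\
-8\int|\nabla_j\nabla_l\phi|^2\mu_j\mu_l+O_\lambda(\|\tau\D\bmu\|^2).
\end{multline}
The error collects the terms containing curvature, $\nabla^3\phi$ or $\nabla^4\phi$. There are no boundary terms, since an integration by parts in $y$ is only made against $\mu_2\in H_0^2(Y)$.

Because $P_2^*\mu_1=0$, the cross term in $\|F\|^2$ is $2\langle[P_2^*,P_1]\mu_1,\mu_2\rangle$. Using \eqref{eq:phi}, we obtain
\begin{multline*}
\|F\|^2=\sum_j\|P_j^*\mu_j\|^2+8\int\nabla^2\phi(\xi,\xi)-8nT^2\|u\|^2\\
+O_\lambda\big(\|\tau\D\bmu\|^2+KT\|\bmu\|^2\big),
\end{multline*}
where $\xi=(D_1\mu_1,D_2\mu_2)$. Also
\[
\|D_j\mu_j\|^2=\|\nabla_j\mu_j\|^2+\int(|\nabla_j\phi|^2+\Delta_j\phi)\mu_j^2\gtrsim\|\tau\D_j\mu_j\|^2 .
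\]
Lemma \ref{lem:geo} and the convexity of $\psi$ now give, with $c\approx1$,
\begin{equation}\label{eq:start}
\tfrac{36}5T\|G\|^2-8nT^2\|u\|^2+c\Q_0\le\|F\|^2+C_\lambda KT\|\bmu\|^2 .
\end{equation}

\emph{Step 2: the gain from curvature.} By \eqref{eq:comm},
\[
\|P_j\mu_j\|^2\le\|P_j^*\mu_j\|^2+C_\lambda T\|\tau\D\bmu\|^2 .
\]
Then \eqref{eq:diff} shows that $T\|d\,\nabla_jd\cdot\nabla_j\mu_j\|^2\le o(1)\Q$. Since $h_j\le C_\lambda d^2$, this controls the component of $\nabla_j\mu_j$ missing from $\Q_0$. The normal components of $D_j\mu_j$ and $\nabla_j\mu_j$ differ by $O_\lambda(K)\mu_j$. Hence $\|\kappa_j^{1/2}\nabla_j\mu_j\|^2\lesssim\Q$.

Next, $|\nabla\kappa_j|\le C_\lambda\tau_*$, and so
\[
\langle P_j^*\mu_j,\kappa_j\mu_j\rangle=\int\kappa_j\big(|\nabla_j\phi|^2\mu_j^2-|\nabla_j\mu_j|^2\big)+o(1)\Q .
\]
We have $\tau^2\lesssim|\nabla_j\phi|^2+T$, $T\kappa_j\lesssim K\tau^2$ and $\kappa_j\le o(1)\tau^2$. It follows that
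\begin{equation}\label{eq:s2}
\|\kappa_j^{1/2}\tau\D_j\mu_j\|^2\lesssim\Q .
\end{equation}

\emph{Step 3: the gain from $\psi$.} Pair \eqref{eq:G} with $\chi_2^2E\mu_1$ and integrate by parts. The interior estimate for $\nabla_2\mu_1$ gives
\[
K\|\chi_2E\mu_1\|^2\le C_\lambda\big(\|G\|\|\mu_1\|+\|\mu_1\|^2+\|u\|\|\tau\mu_1\|\big)\le C_\lambda T^{-1}K^{-1/2}\Q .
\]
Since $|E|\ge2$ on the diagonal, $1\le C_\lambda(|\chi_2E|^2+d^2)$. Together with $\|u\|^2\le T^{-2}\Q$, this yields
\begin{equation}\label{eq:s3}
KT\|\bmu\|^2\le C_\lambda K^{-1/2}\Q .
\end{equation}

\emph{Step 4: ellipticity along the diagonal.} Let $\rho=T\nabla_1d^2/2=-T\Gamma\nabla_2d^2/2$. By \eqref{eq:diff} and \eqref{eq:phi}, we have pointwise
\[
\sum_jP_j^*\mu_j-F=4\rho\cdot G+(4T^2d^2+2nT)u+O_\lambda(K\tau|\D\bmu|).
\]
This bounds $\tau u$. We then bound $\nabla_2u$ by the interior estimate, using $P_2^*u=P_2^*\mu_2$, and $Z\mu_1$ by \eqref{eq:G}. For $b=1$ or $b=\varpi^{1/2}$ the result is
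\begin{equation}\label{eq:s4}
T^{1/2}\big(\|bZ\mu_1\|'+\|b\tau\D_2u\|'\big)\lesssim\Q^{1/2}+C_\lambda KT^{1/2}\|b\D\bmu\|.
\end{equation}
If $b=\varpi^{1/2}$, the last term is at most $\|\tau\D\bmu\|$ for large $T$. If $b=1$, we use $\|\D\bmu\|\lesssim\|\mu_1\|+T^{-1}\Q^{1/2}$. This proves \eqref{eq:b1}--\eqref{eq:b3} with $\Q^{1/2}$ in place of $\|F\|$.

\emph{Step 5: the negative term.} We claim that
\begin{equation}\label{eq:s5}
T\|G\|^2\ge(2n-2)T^2\|u\|^2-o(1)\Q .
\end{equation}
Let $\ell=K^{-1/3}$. Choose cutoffs $\zeta_\nu$, supported in balls of radius $\ell$ with bounded overlap, centred at points $(x_\nu,x_\nu)$. We require $|\nabla\zeta_\nu|\le C_\lambda/\ell$ and $\sum\zeta_\nu^2\le1$, with equality where $d\le c_\lambda\ell$. In normal coordinates at $x_\nu$, set
\[
G_\nu=\big(\partial_x+\partial_y-KE(x_\nu,x_\nu)\big)(\zeta_\nu\mu_1)-\big(\partial_y-T(y-x)\big)(\zeta_\nu u).
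\]
In these coordinates $\Gamma=I+O_\lambda(\ell d)$ and $\partial_yd^2/2=y-x+O_\lambda(\ell d)$. Thus
\[
|G_\nu-\zeta_\nu G|\le C_\lambda\Big(\ell\big(d|\nabla_2\mu_1|+\tau|\D_2u|+K|\mu_1|\big)+\ell^{-1}|\mu_1|+K|u|\Big)
\]
on the support of $\zeta_\nu$. By \eqref{eq:s2}--\eqref{eq:s4},
\[
T\sum_\nu\|G_\nu-\zeta_\nu G\|^2\le C_\lambda\big(\ell^2K^{1/2}+\ell^{-2}K^{-1}+K^2/T\big)\Q=o(1)\Q .
\]

Use the variables $x$ and $z=y-x$, and take the Fourier transform in $x$. At each frequency, the first term of $G_\nu$ is a multiple of one fixed complex vector. Choose $n-1$ orthonormal complex vectors $e$ whose bilinear product with that vector vanishes. Each satisfies
\[
\|e\cdot(\partial_z-Tz)v\|_{L^2}^2=\|\bar e\cdot(\partial_z+Tz)v\|_{L^2}^2+2T\|v\|_{L^2}^2 .
\]
Hence $\|G_\nu\|^2\ge(2n-2)T\|\zeta_\nu u\|^2$ in the Euclidean norms, which differ from ours by factors $1+o(1)$. The region $d\ge c_\lambda\ell$ contributes at most $C_\lambda\ell^{-2}\|\tau\bmu\|^2=o(1)\Q$ to $T^2\|u\|^2$. Summing over $\nu$ proves \eqref{eq:s5}.

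For $n\ge3$ we have $7(2n-2)-8n\ge4$. So \eqref{eq:start}, \eqref{eq:s3} and \eqref{eq:s5} imply $\Q\lesssim\|F\|^2+o(1)\Q$, which completes the proof.
\end{proof}

Apply the proposition to pairs $(0,\beta)$ and localize in $x$. For each fixed $x$ and each $\beta\in H_0^2(Y)$ we get
\begin{equation}\label{eq:fibre}
\|b(T+\kappa_2)^{1/2}\tau\D_2\beta\|_{L^2(Y)}\lesssim\|bP_2\beta\|_{L^2(Y)},
\end{equation}
first for $b=1$. It then holds for every weight, since \eqref{eq:slow} gives
\begin{equation}\label{eq:slowc}
|[P_2,b]\beta|\lesssim\eta\,bT^{1/2}\tau|\D_2\beta| .
\end{equation}
Consequently every $h\in L^2(Y)$ has a unique orthogonal decomposition
\[
h=\Pi h+P_2\beta,\qquad P_2^*\Pi h=0,\qquad\beta\in H_0^2(Y).
\]
The decomposition depends smoothly on $x$. Put $V_i=\chi_1\chi_2Z_i$ and $V=(V_i)$.

\begin{lemma}\label{lem:proj}
For every weight $b$,
\begin{equation}\label{eq:proj}
\|b\Pi h\|+\|bP_2\beta\|+\|b(T+\kappa_2)^{1/2}\tau\D_2\beta\|\lesssim\|bh\|,
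\end{equation}
and the same holds in the norm $\|\cdot\|_+$. Moreover,
\begin{equation}\label{eq:projZ}
\|bV\Pi h\|\lesssim\|bVh\|+C_\lambda\|bT^{-1/2}\tau h\|_+ .
\end{equation}
\end{lemma}

\begin{proof}
Suppose more generally that $h=\pi+P_2\beta$, where
\[
|\langle\pi,P_2z\rangle|\le R\|b^{-1}P_2z\|\qquad\text{for all }z\in L^2(B_3;H_0^2(Y)).
\]
We may assume \eqref{eq:slow} with $\eta$ small. Taking $z=b^2\beta$ and using \eqref{eq:fibre} and \eqref{eq:slowc}, we find
\begin{equation}\label{eq:gen}
\|b\pi\|+\|bP_2\beta\|\lesssim\|bh\|+R .
\end{equation}
The case $\pi=\Pi h$, $R=0$ gives \eqref{eq:proj}.

Now let $X$ be a component of $\nabla_1$ or of $V$. Then
\[
Xh-[X,P_2]\beta=X\Pi h+P_2X\beta,\qquad P_2^*X\Pi h=[P_2^*,X]\Pi h .
\]
For $\nabla_1$ we have $|[X,P_2]z|\lesssim T^{1/2}\tau^2|\D_2z|$. So \eqref{eq:gen} applies with $R\lesssim\|b\tau h\|$ and gives the estimate in $\|\cdot\|_+$.

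For $V$, the commutators with $P_2$ and $P_2^*$, applied to $z$, are supported in $\frac9{10}Y$ and bounded by $C_\lambda\tau^2(|\D_2^2z|+|\D_1\D_2z|)$. By interior estimates and the bounds already proved, both $\|b[X,P_2]\beta\|$ and $R$ are at most $C_\lambda\|bT^{-1/2}\tau h\|_+$. This gives \eqref{eq:projZ}.
\end{proof}

The next lemma converts sources in divergence form into $L^2$ sources.

\begin{lemma}\label{lem:shift}
If $F_1$ is of class $H^1$ in $y$ and supported in $\frac34\overline Y$, then $\D_2^*F_1=P_2\nu+F_2$, where $\nu$ takes values in $H_0^2(Y)$ and
\[
\|\tau^2\D_2\nu\|_-+\|F_2\|_-\lesssim\|F_1\|_- .
\]
The same bound holds in $L^2(Y)$ for each fixed $x$.
\end{lemma}

\begin{proof}
Solve $(\D_2^*\D_2+C_0)v=\D_2^*F_1$ in $H_0^1(Y)$, with $C_0\approx1$ large. The map $F_1\mapsto\D_2v$ is symmetric. By the energy estimate it is bounded on $L^2(Y)$, also with the weight $\tau^{-1}$. Differentiating in $x$ shows that it is bounded for $\|\cdot\|_+$, and hence by duality for $\|\cdot\|_-$. Take $\nu=-\chi_2\tau^{-2}v$. Then $F_2=c\cdot\D_2v$ with $|\D_1c|\lesssim1$.
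\end{proof}

We also need to commute $\PP$ with $b=\varpi^{-1}$ and $b=N^{-2}$. Both are functions of $d^2$ and $k_1+k_2$. Since $|\nabla_1d|=|\nabla_2d|$ and $(\Delta_1-\Delta_2)d^2=O_\lambda(d^2)$, we have $|(\Delta_1-\Delta_2)b|\le C_\lambda T^{1/2}b$. Therefore
\begin{align}
b^{-1}[\PP,b]\bmu&=2\nabla_1\log b\cdot G+2Z\log b\cdot\Gamma D_2\mu_2+\frac{\Delta_2b}bu+\frac{(\Delta_1-\Delta_2)b}b\mu_1\notag\\
&=K^{-3/10}T^{1/2}c\cdot(Z\mu_1,\tau\D_2u,K\mu_1)+\tau c'\cdot(\mu_1,\D_2\mu_2).\label{eq:twist}
\end{align}
Here $|\D_1c|+|\D_1c'|\le C_\lambda$, and $c,c'$ vanish where $b$ is locally constant.

Define
\[
\NN(\bmu)=\|\kappa_1^{1/2}\tau\mu_1\|_++\|\kappa_2^{1/2}\tau\D_2\mu_2\|_-+T^{1/2}\big(\|Z\mu_1\|'+\|\tau\D_2u\|_-'\big).
\]

\begin{proposition}\label{pr:rough}
Let $\mu_1\in H^1(B_3;L^2(Y))$ and $\mu_2\in H^{-1}(B_3;H_0^2(Y))$ satisfy
\[
P_2^*(\varpi\mu_1)=0,\qquad\PP\bmu=F_0+\D_2^*F_1,
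\]
with $F_1$ as in Lemma \ref{lem:shift}. Suppose that $\bmu,F_0,F_1$ are supported where $x\in\overline{B_1}$. Then
\[
\NN(\varpi\bmu)\lesssim\|\varpi F_0\|_-+\|\varpi F_1\|_-+\|\tau\mu_1\| .
\]
\end{proposition}

\begin{proof}
We first assume instead that $P_2^*\mu_1=0$, and prove
\begin{equation}\label{eq:untw}
\NN(\bmu)\lesssim R+C_\lambda KT^{1/2}\|\mu_1\|,\qquad R=\|F_0\|_-+\|F_1\|_- .
\end{equation}
Take $\nu$ and $F_2$ from Lemma \ref{lem:shift}. Solve $\D_1^*\D_1v=F_0+F_2$ in $H_0^1(B_3;L^2(Y))$, and let $h=-\chi_1\tau^{-2}v$. Then
\[
\PP\bmu=P_1h+P_2\nu+F,\qquad\|\tau^2h\|_++\|\tau^2\D_2\nu\|_-+\|F\|\lesssim R .
\]
Write $h=\Pi h+P_2\beta$ and set $\bmu'=(\Pi h,\nu+P_1\beta)$. By Lemma \ref{lem:proj},
\[
\|(T+\kappa_2)^{1/2}\tau\D_2P_1\beta\|_-\lesssim\|(T+\kappa_2)^{1/2}\tau^3\D_2\beta\|_+\lesssim R,\qquad\|\tau^2\Pi h\|_+\lesssim R .
\]
Using $T+\kappa_j\lesssim\tau^2$ and the interior estimate for $\Pi h$, we get $\NN(\bmu')\lesssim R$.

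The pair $\bmu''=\bmu-\bmu'$ satisfies $\PP\bmu''=F\in L^2$, and it is regular. To see this, let $\Pi_0$ be the orthogonal projection of $L^2(Y)$ onto harmonic functions. Then $\Delta_1\Pi_0e^{-\phi}\mu_1''\in L^2$. So $\mu_1''=\Pi e^\phi\Pi_0e^{-\phi}\mu_1''$ is of class $H^2$ in $x$, and then $P_2\mu_2''\in L^2$. Proposition \ref{pr:basic} now gives \eqref{eq:untw}.

Under the stated hypotheses, apply \eqref{eq:untw} to $\varpi\bmu$, using
\[
\PP(\varpi\bmu)=\varpi\PP\bmu-\varpi[\PP,\varpi^{-1}](\varpi\bmu).
\]
By \eqref{eq:twist}, the last term has $\|\cdot\|_-$ norm at most $o(1)\NN(\varpi\bmu)+C_\lambda KT^{1/2}\|\varpi\mu_1\|$. Finally, $C_\lambda KT^{1/2}\varpi\le\tau$ for large $T$.
\end{proof}

The last result of this section supplies the solutions that replace products of complex geometrical optics solutions. They oscillate at frequency at most $N$ along the diagonal.

Let $\Phi\in H^1(B_3;L^2(Y))$ satisfy $P_2^*\Phi=0$. Let $\A_0(\Phi)$ be the least constant such that $|\langle\mu_1,\Phi\rangle|\le\A_0(\Phi)\|\PP\bmu\|$ for all regular pairs. By \eqref{eq:b1}, $\A_0(\Phi)\lesssim\|w^{-1}\Phi\|$. Put
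\[
\A(\Phi)=\A_0(\Phi)+\|T^{-1/2}\varpi^{-1/2}N^{-2}V\Phi\|+\|\tau^{-2}\Phi\|_+ .
\]

\begin{proposition}\label{pr:test}
There is $U\in L^2(B_3\times Y)$ with $P_1^*U=\Phi$ and $P_2^*U=0$ such that, for $O=B_2\times\frac45Y$,
\[
\|\D_1U\|_{L^2(B_2\times Y)}+\|\D^2U\|_{L^2(O)}+\|N^{-1}\D ZU\|_{L^2(O)}\lesssim\A(\Phi).
\]
\end{proposition}

\begin{proof}
Given a pair of test functions, write $\mu_1=\Pi\mu_1+P_2\beta$. The regular pair $(\Pi\mu_1,\mu_2+P_1\beta)$ has the same image under $\PP$ and the same pairing with $\Phi$. The Hahn--Banach theorem therefore gives a solution $U_0\in L^2$ of the two equations.

Let $\mathcal K\subset L^2$ be the joint kernel of $P_1^*$ and $P_2^*$. Set
\[
\mathcal L=\sum_iV_i^*V_i,\qquad b=N^{-2},\qquad\mathcal B=1+b\mathcal L .
\]
By interior estimates, $\mathcal B$ is bounded from $\mathcal K$ to $L^2$, and $\mathcal BU_0\in L^2$. Since $|Vb|\le C_\lambda b$ and $b=o(1)$,
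\begin{equation}\label{eq:coer}
\langle\mathcal BU,U\rangle\ge\tfrac12\big(\|U\|^2+\|N^{-1}VU\|^2\big).
\end{equation}
The Lax--Milgram lemma gives $U\in U_0+\mathcal K$ with $\mathcal BU\perp\mathcal K$. So $\mathcal BU$ is a limit of functions $\PP\bmu$, where $\bmu$ is regular and smooth in the interior. For such a pair,
\begin{equation}\label{eq:four}
\langle\PP\bmu,\mathcal BU\rangle=\langle\mu_1,\Phi\rangle+\langle V(b\mu_1),V\Phi\rangle-\langle[\PP,b]\bmu,\mathcal LU\rangle+\langle[\mathcal L,\PP]b\bmu,U\rangle .
\end{equation}

By \eqref{eq:b1}, the first two terms are $\lesssim\A(\Phi)\|\PP\bmu\|$. By \eqref{eq:twist} and Proposition \ref{pr:basic}, the third is at most
\[
C_\lambda\big(K^{1/4-3/10}+K^{-1/2}\big)\|\PP\bmu\|\,\|b\mathcal LU\|\le o(1)\|\PP\bmu\|\,\|\mathcal BU\| .
\]

The fields $V_i$ are tangent to the diagonal. Hence their iterated commutators with $P_j$ have the form $\tau^2c\cdot\D^2$, with all $\D^lc$ bounded by constants $C_\lambda$. It follows that $[\mathcal L,P_j]=\sum_iE_iV_i+E_0$, with operators $E_i$ of that form. Write $\mu_2=u-\mu_1$. We move each $E_i$ onto $U$, and in the terms containing $u$ we move $V_i$ as well. The fourth term of \eqref{eq:four} is then at most
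\[
C_\lambda\big(\|b\tau^2Z\mu_1\|'+\|b\tau^2\mu_1\|+\|b\tau^3u\|'\big)\|\D^3U\|_{\rm loc}.
\]
Now $b\tau^2\le C_\lambda K^{-3/10}T^{1/2}$ and $\|\D^3U\|_{\rm loc}\le C_\lambda(\|U\|+\|\tau^{-2}\Phi\|_+)$. By \eqref{eq:b2} and \eqref{eq:b3}, this term is at most $o(1)\|\PP\bmu\|(\|\mathcal BU\|+\A(\Phi))$.

We conclude that $\|\mathcal BU\|\lesssim\A(\Phi)$. By \eqref{eq:coer}, $\|U\|+\|N^{-1}VU\|\lesssim\A(\Phi)$. The remaining derivatives are bounded by interior estimates for $U$ and $Z_iU$. For $Z_iU$ we use $N^{-1}\tau^{-2}\lesssim T^{-1/2}\varpi^{-1/2}N^{-2}$.
\end{proof}

\section{Stability estimates}\label{sec:st}

We first perform a Liouville transform at the local frequency. Where $y\notin\frac12Y$, the function $\tau$ is comparable to a constant. We can thus interpolate, with a fixed cutoff, to obtain $\tilde\tau\approx\tau$ which equals $\tau$ for $y\in\frac12Y$ and is constant for $y\notin\frac34Y$. Writing $x_1=x$ and $x_2=y$, define
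\[
\varrho_j=e^{-t(x_j)}/\tilde\tau,\qquad\alpha_j=a_j^{\varrho_j}(x_j),\qquad m_j=\lambda^{-1/2}\varpi(T+\kappa_j)^{1/2}(\tau\tau_*)^{-1/2}.
\]
Let $L_1$ act in $x$ and $L_2$ in $y$, and put
\[
\tilde P_1=e^{\phi-\alpha_1-\alpha_2}L_1e^{-\phi-\alpha_1+\alpha_2},\qquad
\tilde P_2=e^{\phi-\alpha_1-\alpha_2}L_2e^{-\phi+\alpha_1-\alpha_2}.
\]

\begin{lemma}\label{lem:pert}
We have $\tilde P_j=P_j+\D_j^*\tau^2M_j\D_j$, where the matrices $M_j$ satisfy
\[
|M_1|\lesssim m_1,\qquad|\D_1M_2|\lesssim m_2,\qquad M_2=0\ \text{ for }y\notin\tfrac34Y .
\]
On the set $\{s\le3\}$,
\begin{equation}\label{eq:osc}
M_j=\tau^{-1}\sum_iZ_iM_{ji}+O_\lambda(\tau^{-1}),\qquad|\D M_{ji}|\lesssim m_j .
\end{equation}
The same is true if $\alpha_1$ is replaced by $-\alpha_1$ in $\tilde P_2$.
\end{lemma}

\begin{proof}
For a test function $\vartheta$ of mean zero, write $[\vartheta]_j=(a_j*\vartheta_{\varrho_j})(x_j)$. At scales $\lesssim T^{-1/2}$ the H\"older seminorm of $a_j$ is $\lesssim1$, so $|[\vartheta]_j|\lesssim\varrho_j^{1/2}$. This function vanishes unless $x_j\in B_2$, where $e^{-t}\le4k/\lambda$. By \eqref{eq:sizes},
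\[
|a_j-\alpha_j|+|\D[\vartheta]_j|\lesssim m_j .
\]

We treat $j=1$; the other case is symmetric. We have
\[
-\langle\tilde P_1v,z\rangle=\int e^{2(a_1-\alpha_1)}(D_1-\nabla_1\alpha_1+\nabla_1\alpha_2)v\cdot(\nabla_1+\nabla_1\phi-\nabla_1\alpha_1-\nabla_1\alpha_2)z .
\]
With $\vartheta_0=-\sum_i\partial_i(x^i\varphi)$,
\[
\nabla\alpha_j=\varrho_j^{-1}\sum_i[\partial_i\varphi]_j\nabla x_j^i+[\vartheta_0]_j\nabla\log\varrho_j .
\]
Terms that are at least quadratic in $a_1-\alpha_1$ and $\tau^{-1}\nabla\alpha_j$ contribute $O_\lambda(\tau^{-1})$ to $M_1$. The term linear in $\nabla_1\alpha_1$ is $-\nabla_1\alpha_1\cdot\nabla_1(vz)$. In it, we integrate by parts the part containing $[\partial_i\varphi]_1$.

Up to $O_\lambda(\tau^{-1})$, the entries of $M_1$ are then sums of terms
\[
c\,(a_1-\alpha_1)\qquad\text{and}\qquad c\,[\vartheta]_l,\quad\vartheta\in\{\vartheta_0,\ \partial_i\vartheta_0,\ \partial_i\partial_{i'}\varphi\},
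\]
where $|\D c|\lesssim1$ and $|Zc|\le C_\lambda$. Terms with $l=2$ carry a factor $\tau^{-1}\nabla_1\log\varrho_2$, which is $O_\lambda(T^{-1})$ where $s\ge1$. Where $s\le3$ we have $m_1\approx m_2$. Since $m_j\ge c_\lambda\tau^{-1/2}$, this proves the size bound. Differentiating in the other variable costs at most a factor $\tau$. For $y\notin\frac34Y$ we have $a_2=\alpha_2=0$ and $\nabla_2\alpha_1=0$, so $M_2=0$.

Each $\vartheta$ in the list has vanishing moments of orders zero and one. Hence $\vartheta=\sum_i\partial_i\vartheta^i$, with test functions $\vartheta^i$ of mean zero. The $x_l$-components of the $Z_i$ form an orthonormal frame, and $Z\log\varrho_l=O_\lambda(1)$. Therefore, on $\{s\le3\}$,
\[
[\vartheta]_l=\tau^{-1}\sum_{i,i'}c_{ii'}Z_{i'}[\vartheta^i]_l+O_\lambda(\tau^{-3/2}),
\]
with coefficients $c_{ii'}$ as above. Finally,
\[
a_l-\alpha_l=-\int_0^1(a_l*(\vartheta_0)_{\sigma\varrho_l})(x_l)\,\frac{d\sigma}\sigma .
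\]
This function has the same representation, with $[\vartheta^i]_l$ replaced by $\int_0^1a_l*(\vartheta_0^i)_{\sigma\varrho_l}\,d\sigma$. The gradient of this integral is $\lesssim\tau m_l\int_0^1\sigma^{-1/2}d\sigma$. This proves \eqref{eq:osc}.
\end{proof}

From now on $r=T^{-1/2}$. A kernel $\hat\mu_1$ of $W$ may be changed by adding $L_2\hat\beta$, where $\hat\beta$ takes values in $H_0^2(Y)$. We use this freedom as follows.

\begin{lemma}\label{lem:gauge}
For large $\lambda$, the operator $W$ has a kernel $\hat\mu_1=e^{-\phi-\alpha_1+\alpha_2}\mu_1$ in $H_0^1(B_1;L^2(Y))$ with $P_2^*(\varpi\mu_1)=0$.
\end{lemma}

\begin{proof}
Let $\hat P_2$ be $\tilde P_2$ with $\alpha_1$ replaced by $-\alpha_1$. We may add $\hat P_2\beta$ to $\mu_1$. So it suffices to show that $P_2^*\varpi\hat P_2:H_0^2(Y)\to H^{-2}(Y)$ is invertible for each $x$; the inverse is then smooth in $x$. By G\aa rding's inequality this operator is Fredholm of index zero.

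Let $\varpi^{-1}\beta$ be in its kernel, and put $R=\|(T+\kappa_2)^{1/2}\tau\D_2\beta\|_{L^2(Y)}$. By Lemma \ref{lem:pert} and \eqref{eq:slowc},
\[
P_2^*(P_2\beta+F_0+\D_2^*F_1)=0,\qquad\|F_0\|_{L^2(Y)}+\|F_1\|_{L^2(Y)}\lesssim\lambda^{-1/2}R .
\]
With the notation of Lemma \ref{lem:shift}, this says that $P_2(\beta+\nu)=-(1-\Pi)(F_0+F_2)$. Then \eqref{eq:fibre} gives $R\lesssim\lambda^{-1/2}R$, and so $\beta=0$.
\end{proof}

Next we choose a kernel for the right side of \eqref{eq:W}. Let $B(x,r)$ be the geodesic ball. For $z\in L^2(B(x,r))$, let $v$ be its orthogonal projection onto the solutions of $L_2v=0$ in that ball, and set $J_xz=(v(x),r\nabla v(x))$. By Schauder estimates,
\begin{equation}\label{eq:J}
|J_xz|\le Cr^{-n/2}\|z\|_{L^2(B(x,r))}.
\end{equation}
In the integral in \eqref{eq:W}, express $v(x)$ and $\nabla v(x)$ through $J_xv$. This represents the integral by a kernel supported in $\{d\le r\}$. Adding the kernel of the boundary term, we obtain $\hat f\in H^{-1}(B_3;L^2(Y))$.

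The difference $\hat f-L_1\hat\mu_1$ annihilates $\mathcal S$. It therefore equals $L_2\hat\mu_2$ for a unique $\hat\mu_2\in H^{-1}(B_3;H_0^2(Y))$. Set $\hat\mu_2=e^{-\phi+\alpha_1-\alpha_2}\mu_2$ and $\hat f=e^{-\phi+\alpha_1+\alpha_2}f$. Then
\begin{equation}\label{eq:main}
\PP\bmu=f-\sum_j\D_j^*\tau^2M_j\D_j\mu_j ,
\end{equation}
and all terms are supported where $x\in\overline{B_1}$.

\begin{lemma}\label{lem:source}
Let $\E=C\big(r^{-(n+3)/2}\omega(r)+e^{CT}\varepsilon\big)$, with $C$ large enough. Then $\|\varpi f\|_-\le\E$. If $U$ is given by Proposition \ref{pr:test}, then $|\langle f,U\rangle|\le\E\A(\Phi)$.
\end{lemma}

\begin{proof}
The boundary term is covered by $Ce^{CT}\varepsilon$, so we consider the rest of $f$. On $\{d\le3r\}$ we have
\[
|\phi|+r\tau\le C,\qquad\varpi\le Cr^{1/2},\qquad N\le Cr^{-1/2}.
\]
By \eqref{eq:J} and \eqref{eq:mod}, $\|f\|_-\le Cr^{-2-n/2}\omega(r)$. This proves the first bound.

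Let $H=e^\phi U$. Both $H$ and $\nabla_1H$ are harmonic in $y$. If $z$ is harmonic in $B(x,2r)$, then
\[
|J_xz-(z(x),r\nabla z(x))|\le Cr^{1/2-n/2}\|z\|_{L^2(B(x,2r))}.
\]
To see this, compare $z$ with the $L_2$-solution having the same values on $\partial B(x,3r/2)$. Schauder estimates apply, and the rescaled $C^{0,1/2}$ norm of $a_2-a_2(x)$ is at most $Cr^{1/2}$.

On $\{d\le3r\}$ we also have $|\alpha_j-a_j(x)|+r|\nabla\alpha_j|+|p-p^r|\le Cr^{1/2}$. Since $\langle f,U\rangle=\langle\hat f,e^{-\alpha_1-\alpha_2}H\rangle$, it follows that
\[
\Big|\langle f,U\rangle-\int_{B_1}\big(2(p^r-p)H_1+\nabla p^r\cdot H_0\big)\Big|\le Cr^{-(n+3)/2}\omega(r)\A(\Phi),
\]
where $H_0(x)=ZH(x,x)$ and $H_1(x)=\operatorname{tr}\nabla_1\nabla_2H(x,x)$.

Differentiating a restriction to the diagonal amounts to applying $Z$. Moreover, $\Delta_2Z_iH=[\Delta_2,Z_i]H$ involves only derivatives in $y$. Interior estimates in $y$ and Proposition \ref{pr:test} give
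\[
\|H_0\|_{L^2(B_1)}+r^2\|H_1\|_{H^1(B_1)}\le Cr^{-n/2}r^{-1/2}\A(\Phi).
\]
The second bound now follows from \eqref{eq:mod}.
\end{proof}

\begin{proposition}\label{pr:key}
For all sufficiently small $r$, and with $h=r^{1/3}$,
\begin{equation}\label{eq:key}
\|q^h\|_{H^1}\le C\big(r^{-1/2}\omega(r)+e^{C/r^2}\varepsilon\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\X=\|w\mu_1\|+\NN(\varpi\bmu)$, which is finite. We have
\begin{equation}\label{eq:X}
\|w\mu_1\|_++\|w\D_2\mu_1\|'+\|w\D_2\mu_2\|_-'+T^{1/2}\|\varpi Z\mu_1\|'\lesssim\X .
\end{equation}
Indeed, the bound for $\nabla_2\mu_1$ is the interior estimate for $\varpi\mu_1$. For $y\in\frac9{10}Y$ we then use $\nabla_1=Z-\Gamma\nabla_2$, $\mu_2=u-\mu_1$ and $w\lesssim T^{1/2}\varpi\tau$. Elsewhere $\varpi=1$.

\emph{Step 1.} Apply Proposition \ref{pr:rough} to \eqref{eq:main}. Since
\[
\varpi\tau^2m_j\lesssim\lambda^{-1/2}(w+\varpi\kappa_j^{1/2}\tau),\qquad\tau\le K^{-1/2}w,
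\]
Lemmas \ref{lem:pert} and \ref{lem:source} give
\begin{equation}\label{eq:hi}
\NN(\varpi\bmu)\lesssim\E+\lambda^{-1/2}\X .
\end{equation}

\emph{Step 2.} We claim that, for every $\Phi$ as in Proposition \ref{pr:test},
\begin{equation}\label{eq:lo}
|\langle\mu_1,\Phi\rangle|\lesssim(\E+\lambda^{-1/2}\X)\A(\Phi).
\end{equation}
The left side equals $|\langle\PP\bmu,U\rangle|$. By \eqref{eq:main} and Lemma \ref{lem:source}, it remains to bound $\int\tau^2M_j\D_j\mu_j\cdot\D_jU$. Let $\zeta$ be a fixed cutoff, equal to one for $s\le1$ and supported in $\{s\le2\}$.

On the support of $1-\zeta$ we have $\varpi=1$ and $\tau^2m_j\lesssim\lambda^{-1/2}\kappa_j^{1/2}\tau$. This part is therefore $\lesssim\lambda^{-1/2}\X\A(\Phi)$. For $j=2$ we use here the duality between $\|\cdot\|_-$ and $\|\cdot\|_+$.

On the support of $\zeta$, \eqref{eq:sizes} gives
\begin{equation}\label{eq:crit}
\tau m_j\lesssim\lambda^{-1/2}T^{1/2}\varpi,\qquad\tau m_jN\lesssim\lambda^{-1/2}w .
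\end{equation}
Write $\mu_2=u-\mu_1$. By the first inequality, the term containing $u$ is $\lesssim\lambda^{-1/2}\X\A(\Phi)$.

In the terms containing $\mu_1$, insert \eqref{eq:osc} and integrate by parts in $Z_i$. When $Z_i$ falls on $\D_j\mu_1$, commute it with $\D_j$ and move $\D_j$ onto $M_{ji}\D_jU$. With all norms taken over the support of $\zeta$, we get
\begin{multline*}
\Big|\int\zeta\tau^2M_j\D_j\mu_1\cdot\D_jU\Big|\lesssim\|\tau m_jZ\mu_1\|\,\|\D^2U\|\\
+\|\tau m_jN\D\mu_1\|\,\|N^{-1}\D ZU\|+C_\lambda\|\tau\D\mu_1\|\,\|\D U\| .
\end{multline*}
By \eqref{eq:crit} and \eqref{eq:X}, this is $\lesssim(\lambda^{-1/2}+C_\lambda K^{-1/2})\X\A(\Phi)$. This proves \eqref{eq:lo}.

\emph{Step 3.} Take $\Phi=\Pi(w^2\mu_1)$, so that $w^2\mu_1=\Phi+P_2\beta$. Since $\varpi\mu_1$ is orthogonal to $P_2(\varpi^{-1}\beta)$, estimates \eqref{eq:slowc} and \eqref{eq:proj} give $|\langle\mu_1,P_2\beta\rangle|\le o(1)\|w\mu_1\|^2$. Thus
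\[
\|w\mu_1\|^2\le2\langle\mu_1,\Phi\rangle .
\]
For large $T$,
\[
T^{-1/2}\varpi^{-1/2}N^{-2}w^2\le T^{1/2}\varpi^{3/2}+KT^{-1/2}\varpi^{-5/2}\lesssim T^{1/2}\varpi .
\]
Hence Lemma \ref{lem:proj} and \eqref{eq:X} show that $\A(\Phi)\lesssim\X$. Combining \eqref{eq:hi} and \eqref{eq:lo}, we obtain
\[
\X^2\lesssim(\E+\lambda^{-1/2}\X)\X .
\]
The implicit constant does not depend on $\lambda$. We now fix $\lambda$ large, and then $K$. For all large $T$ it follows that
\begin{equation}\label{eq:closed}
\|\mu_1\|\le Cr\E,\qquad|\langle\mu_1,\Phi\rangle|\le C\E\A(\Phi)\quad\text{for every }\Phi .
\end{equation}

\emph{Step 4.} For a function $v$ on $B_3\times Y$, let $Iv(x)=\int_Ye^{-\phi}v\,dy$. Recall that $\int_Y\hat\mu_1\,dy=W1=1-e^{p^r}$. Also $|\alpha_2-\alpha_1-p^r(x)|\le C(d+r)^{1/2}$. Therefore
\begin{equation}\label{eq:qI}
\|q-I\mu_1\|_{L^2}\le C\omega(r)+Cr^{(n+1)/2}\|\mu_1\|\le Cr^{(n+3)/2}\E .
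\end{equation}

Let $\boldsymbol\nu$ be any regular pair. To differentiate $I\nu_1$, insert $\chi_2$, write $\nabla_1=Z-\Gamma\nabla_2$ and integrate by parts in $y$. The part containing $1-\chi_2$ is exponentially small, and $|Z\phi|\le C$. So Proposition \ref{pr:basic} gives
\[
\|I\nu_1\|_{H^1}\le Cr^{1+n/2}\|\PP\boldsymbol\nu\| .
\]
Take $\Phi=z(x)e^{-\phi}$, which satisfies $P_2^*\Phi=0$. The last estimate bounds $\A_0(\Phi)$. Since $\varpi^{-1/2}N^{-2}\le Cr^{3/4}$, we obtain
\[
\A(\Phi)\le Cr^{1+n/2}\big(\|z\|_{H^{-1}}+r^{3/4}\|z\|_{H^1}\big).
\]
Apply \eqref{eq:closed} with $z$ mollified at scale $h$, and note that $r^{3/4}h^{-2}\le1$. By duality, $\|(I\mu_1)^h\|_{H^1}\le Cr^{1+n/2}\E$. Since $h^{-1}\le r^{-1/2}$, estimate \eqref{eq:qI} gives the same bound for $(q-I\mu_1)^h$. This is \eqref{eq:key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We may assume that $\varepsilon$ is small. Choose $r_0$, a fixed multiple of $|\log\varepsilon|^{-1/2}$, so that $e^{C/r^2}\varepsilon\le\varepsilon^{1/2}$ for $r\ge r_0$. We apply \eqref{eq:key} twice.

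First take $r=r_0$ and $h_0=r_0^{1/3}$. Since $\omega(r_0)\le Cr_0^{1/2}$, we get $\|q^{h_0}\|_{H^1}\le C$. Also $\|q-q^{h_0}\|_{L^2}\le Ch_0^{1/2}$. Hence
\[
\omega(r)\le C\big(r+r_0^{1/6}\big)\qquad\text{for all small }r .
\]
Now take $r=r_1:=r_0^{1/6}$ and $h_1=r_1^{1/3}$. Then \eqref{eq:key} gives $\|q^{h_1}\|_{H^1}\le Cr_1^{1/2}$, and so
\[
\|q\|_{L^2}\le Cr_1^{1/2}+\omega(h_1)\le Cr_0^{1/18}\le C|\log\varepsilon|^{-1/36}.
\]
Since $q$ is bounded in $C^{0,1/2}$, interpolation gives
\[
\|q\|_{L^\infty}\le C\|q\|_{L^2}^{1/(n+1)},\qquad\|q\|_{C^{0,\delta}}\le C\|q\|_{L^\infty}^{1-2\delta}.
\]
The theorem follows from $\gamma_1-\gamma_2=\gamma_2\,q(q+2)$. The constants depend on the conductivities only through $M$, so the estimate persists when the preliminary mollification is removed.
\end{proof}

\section{Final discussion}\label{sec:fin}

The exponent $1/2$ enters through \eqref{eq:crit}. Suppose that $k$ is roughly constant and $T^{-1/2}\ll d\ll1/k$. Curvature then provides a gain $w\approx T^{1/2}kd\,\tau$. After one integration by parts along the diagonal, the rough coefficient costs $\lambda^{-1/2}T^{1/2}kd\,\tau$. The two quantities scale in the same way at every such distance. Only the factor $\lambda^{-1/2}$, which comes from the conformal change, separates them.

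The argument therefore gives nothing for H\"older exponents below $1/2$, and we make no claim here about that range. We have not tried to optimize the power of the logarithm. Two questions remain.
\begin{enumerate}
\item Does the estimate $\|\gamma_1-\gamma_2\|_{L^\infty}\le C|\log\varepsilon|^{-1/2}$ hold under the hypotheses of Theorem \ref{th:main}?
\item Does the theorem hold when $A$ is only Lipschitz? Lemma \ref{lem:geo} uses a bound on the curvature of $g_0$, so this case seems to need a different weight.
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{A88} G. Alessandrini, \emph{Stable determination of conductivity by boundary measurements}, Appl. Anal. 27 (1988).
\bibitem{A90} G. Alessandrini, \emph{Singular solutions of elliptic equations and the determination of conductivity by boundary measurements}, J. Differential Equations 84 (1990).
\bibitem{AP} K. Astala and L. P\"aiv\"arinta, \emph{Calder\'on's inverse conductivity problem in the plane}, Ann. of Math. 163 (2006).
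\bibitem{Be} B. Berndtsson, \emph{Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. 169 (2009).
\bibitem{B} R. M. Brown, \emph{Global uniqueness in the impedance-imaging problem for less regular conductivities}, SIAM J. Math. Anal. 27 (1996).
\bibitem{C} A. P. Calder\'on, \emph{On an inverse boundary value problem}, Seminar on Numerical Analysis and its Applications to Continuum Physics, Rio de Janeiro, 1980.
\bibitem{CGR} P. Caro, A. Garc\'ia and J. M. Reyes, \emph{Stability of the Calder\'on problem for less regular conductivities}, arXiv:1205.2487.
\bibitem{CR} P. Caro and K. M. Rogers, \emph{Global uniqueness for the Calder\'on problem with Lipschitz conductivities}, Forum Math. Pi 4 (2016).
\bibitem{CS} P. Caro and M. Salo, \emph{Stability of the Calder\'on problem in admissible geometries}, arXiv:1404.6652.
\bibitem{CJLT} L. Chen, Y. Jiang, H. Liu and L. Tao, \emph{Determining $W^{1,n}$ conductivities for Calder\'on's problem in $\R^n$}, arXiv:2610.01529.
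\bibitem{DKSU} D. Dos Santos Ferreira, C. E. Kenig, M. Salo and G. Uhlmann, \emph{Limiting Carleman weights and anisotropic inverse problems}, Invent. Math. 178 (2009).
\bibitem{H} B. Haberman, \emph{Uniqueness in Calder\'on's problem for conductivities with unbounded gradient}, Comm. Math. Phys. 340 (2015).
\bibitem{HT} B. Haberman and D. Tataru, \emph{Uniqueness in Calder\'on's problem with Lipschitz conductivities}, Duke Math. J. 162 (2013).
\bibitem{Ho} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\bar\partial$ operator}, Acta Math. 113 (1965).
\bibitem{LLS} M. Lassas, T. Liimatainen and M. Salo, \emph{The Poisson embedding approach to the Calder\'on problem}, Math. Ann. 377 (2020).
\bibitem{L} M. Liu, \emph{Boundary measurements and unique continuation for scalar H\"older conductivities}, arXiv:2612.10207.
\bibitem{M} N. Mandache, \emph{Exponential instability in an inverse problem for the Schr\"odinger equation}, Inverse Problems 17 (2001).
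\bibitem{O1} OpenAI, \emph{Nonuniqueness for bounded measurable scalar conductivities in three dimensions}, preprint, github.com/openai/math, 2026.
\bibitem{O2} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, github.com/openai/math, 2026.
\bibitem{PPU} L. P\"aiv\"arinta, A. Panchenko and G. Uhlmann, \emph{Complex geometrical optics solutions for Lipschitz conductivities}, Rev. Mat. Iberoamericana 19 (2003).
\bibitem{SU} J. Sylvester and G. Uhlmann, \emph{A global uniqueness theorem for an inverse boundary value problem}, Ann. of Math. 125 (1987).
\bibitem{T} A. Tarikere, \emph{Reconstruction of rough conductivities from boundary measurements}, arXiv:2001.05155.
\end{thebibliography}

\end{document}
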